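\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Scal}{\mathcal S}
\newcommand{\tz}{\widetilde\zeta}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\bf\Large Asymptotic Stability and Scattering of the Sine-Gordon Kink\\ in Two Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sine-Gordon equation in $\RR^{1+2}$ has a line kink, along which waves of any amplitude can travel. We prove that the kink, with or without such outgoing waves, is asymptotically stable under small, smooth, compactly supported perturbations. No symmetry is assumed. The solution approaches a displaced kink at the rate $t^{-1}$, the displacement converges to a free wave in $\RR^{1+1}$, and the radiation scatters linearly. The main obstacle is that the displacement does not decay at all. We use the Bogomolny defect to turn the problem into a wave-Klein-Gordon system without potential. We then exploit a divergence structure in the wave equation, the extra decay of the Klein-Gordon component near the light cone, and ghost weight energy estimates. To our knowledge, this is the first asymptotic stability theorem for a kink in two space dimensions.
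\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Model problem and main results}

The subject of this paper is the equation
\begin{equation}\label{eq:SG}
-\Box\phi+\sin\phi=0,\qquad \Box=-\del_t^2+\del_x^2+\del_y^2,
\end{equation}
a basic model for domain walls and for flux lines in Josephson junctions. Its kink is the static solution $K(x)=4\arctan e^x$. It satisfies
\[
K'=2\sin(K/2)=2\sech x,\qquad \cos(K/2)=-\tanh x,\qquad K''=\sin K,\qquad \int_\RR (K')^2dx=8 .
\]
Let $f,g$ be smooth real functions with compactly supported derivatives, such that
\begin{equation}\label{eq:outgoing}
f'(t-y)\,g'(t+y)=0\qquad\text{for all } t\ge0,\ y\in\RR .
\end{equation}
Then
\[
\phi_*=K(x-\sigma_*),\qquad \sigma_*=f(t-y)+g(t+y),
\]
solves \eqref{eq:SG} for $t\geq0$. The choice $f=g=0$ gives the kink itself. The choice $g=0$ gives the travelling waves of \cite{VV}. We place no restriction on the size of $f$ and $g$. The initial data are
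\begin{equation}\label{eq:ID}
(\phi,\del_t\phi)(0,\cdot)=(\phi_*,\del_t\phi_*)(0,\cdot)+(\phi_0,\phi_1).
\end{equation}
Since $\sin$ and its derivatives are bounded, smooth data give a global smooth solution. The question is how this solution behaves for large time.

\begin{theorem}\label{thm:main}
Let $f,g$ be as above, let $R\ge1$, and put $N=250$. There are $\eps_0,C>0$, depending only on $f,g,R$, with the following property. Suppose that $\phi_0,\phi_1$ are smooth, are supported in $\{x^2+y^2\le R^2\}$, and satisfy
\[
\|\phi_0\|_{H^{N+4}}+\|\phi_1\|_{H^{N+3}}\le\eps\le\eps_0 .
\]
Then there is a smooth function $\sigma(t,y)$ such that the solution of \eqref{eq:SG}, \eqref{eq:ID} obeys
\begin{equation}\label{eq:thm-decay}
\big|\phi(t,x,y)-K(x-\sigma(t,y))\big|\le C\eps\la t\ra^{-1},\qquad t\ge0 .
\end{equation}
Moreover, there are $f^+,g^+\in C^1(\RR)$ with $\|f^+-f\|_{L^\infty}+\|g^+-g\|_{L^\infty}\le C\eps$ and
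\begin{equation}\label{eq:thm-wave}
\big|\sigma(t,y)-f^+(t-y)-g^+(t+y)\big|\le C\eps\la t\ra^{-1/20},\qquad t\ge0 .
\end{equation}
\end{theorem}

The rate in \eqref{eq:thm-decay} is that of free Klein-Gordon waves in $\RR^{1+2}$. New profiles $f^+,g^+$ are to be expected even when $f=g=0$. Indeed, the equation linearized at $K$ has the non-decaying solutions $\eta(t,y)K'(x)$, where $\eta$ is any free wave in $\RR^{1+1}$.

The second result describes the radiation. Define the \emph{Bogomolny defect}
\begin{equation}\label{eq:zeta}
\zeta=\del_x\phi-2\sin(\phi/2),
\end{equation}
which vanishes on every function of the form $K(x-\sigma(t,y))$. For $a\in\RR$, let $\Tcal_a$ be the right inverse of $\del_x+\tanh(x-a)$ whose range is orthogonal to $K'(x-a)$; see Lemma \ref{lem:T}.

\begin{theorem}\label{thm:scatter}
In the setting of Theorem \ref{thm:main}, there is a solution $\zeta^+$ of $-\Box\zeta^++\zeta^+=0$ with data in $H^1\times L^2$ such that, for $t\ge0$,
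\[
\|\zeta-\zeta^+\|_{H^1}+\|\del_t(\zeta-\zeta^+)\|_{L^2}
+\big\|\phi-K(x-\sigma)-\Tcal_{\sigma}\zeta^+\big\|_{L^2}\le C\eps\la t\ra^{-1/3}.
\]
The norms are taken over $\RR^2$ at time $t$.
\end{theorem}

We have not tried to optimize $N$ or the exponents $1/20$ and $1/3$.

\paragraph{Background and historical notes}

In $\RR^{1+1}$, kinks are orbitally stable \cite{HPW}, and their asymptotic stability has been studied intensively; see \cite{KMM,KMMV}. The sine-Gordon kink was treated with integrable methods in \cite{AMP,CLL}. Without integrability, it was treated by L\"uhrmann and Schlag \cite{LS} for odd perturbations and by Chen and L\"uhrmann \cite{CL} for general ones. Equation \eqref{eq:SG} in $\RR^{1+2}$ is not known to be integrable. Also, the energy argument of \cite{HPW} gives no uniform control of a wall of infinite length, because a long piece of the wall can be displaced at little cost in energy.

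The closest earlier result that we know of is due to Cuccagna \cite{Cu}. He proved asymptotic stability of the planar $\phi^4$ kink in $\RR^{1+3}$ under small compactly supported perturbations. There the displacement is a wave in $\RR^{1+2}$, and it decays. We are not aware of a corresponding theorem for any kink in $\RR^{1+2}$, or of one that allows large waves on the kink.

In a singular limit, walls are close to timelike minimal surfaces on bounded time intervals \cite{Je}. Large travelling waves of the minimal surface equation were studied in \cite{AW}. For global results on null-form systems in $\RR^{1+1}$, see \cite{LYY} for wave equations and \cite{Zh} for a wave-Klein-Gordon system.

Our strategy comes from the work of Dong and Ma \cite{DM} on the Klein-Gordon-Zakharov system in $\RR^{1+2}$; see also \cite{DGL}. They offset the slow decay of a wave component by three devices. They write its equation so that a divergence structure appears. They use that a Klein-Gordon component is smaller near the light cone, where the wave is largest. Finally, they close the top-order estimates with Alinhac's ghost weight \cite{Al}. We adapt these devices to a wave that lives on the wall and has no decay.

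\paragraph{Major difficulties and technical contributions}

The first difficulty is the potential. The linearized operator is $-\del_x^2+1-2\sech^2(x-\sigma)$. It has a zero eigenvalue and a threshold resonance, and it moves with the wall by an amount that need not be small. For a fixed kink, a Darboux transformation removes the potential; this is a key step in \cite{LS}, and related transformations are used in \cite{KMMV}. We use the nonlinear version \eqref{eq:zeta}, which comes from Bogomolny's factorization of the energy \cite{Bo}. A similar change of unknown near harmonic maps appears in \cite{GKT}. The function $\zeta$ solves the \emph{flat} Klein-Gordon equation in the original coordinates, however the wall moves (Proposition \ref{prop:flat}).

The second difficulty is the absence of decay of $\sigma$. We use hyperbolic coordinates, as in \cite{Kl}, but only in the variables $(t,y)$. With $\rho=(t^2-y^2)^{1/2}$, the derivatives of $\sigma$ in the hyperbolic frame have size $1/\rho$. This is borderline for energy estimates, and the constant is large. However, the large terms contain only good derivatives, so a ghost weight absorbs them. We obtain growth of the top-order energy at a rate independent of $f$ and $g$. At low order, we prove that $\zeta=O(1/t)$. Compared with $1/\rho$, this gains the factor $\rho/t$ near the light cone.

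The third difficulty is the force on the wall. Because of the resonance, quadratic terms have size $\rho^{-2}$, and this would cause a logarithmic loss for $\sigma$. We remove one such term by writing the equation for $\sigma$ in divergence form. The other cancels to leading order by parity. What remains contains $\del_x\zeta$, which has better local decay, a fact familiar from one-dimensional problems \cite{LLS,LS}.

\paragraph{Further discussions}

Unlike the main theorem of \cite{DM}, our results assume compact support. They also use the specific form of the sine-Gordon nonlinearity. In particular, they do not cover the $\phi^4$ kink in $\RR^{1+2}$. That kink has an internal mode, which decays more slowly and resonates with waves on the wall \cite{BP}. Condition \eqref{eq:outgoing} excludes collisions of two large waves.

\subsection*{Outline}

Section \ref{sec:pre} fixes notation and collects linear estimates. Section \ref{sec:structure} derives the wave-Klein-Gordon system. Section \ref{sec:stability} contains the bootstrap argument and the proof of \eqref{eq:thm-decay}. Section \ref{sec:scatter} proves \eqref{eq:thm-wave} and Theorem \ref{thm:scatter}. A dispersive estimate is proved in Appendix \ref{sec:app}.

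\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}

We translate time so that the data are given at $t_0=R+1$, and we translate $f,g$ accordingly. By finite speed of propagation, $\phi=\phi_*$ outside the cone $\{x^2+y^2\le(t-1)^2\}$. For $t>|y|$ we write
\[
t=\rho\cosh\chi,\qquad y=\rho\sinh\chi,\qquad s=\log\rho,\qquad \rho_0=t_0=e^{s_0} .
\]
Unless stated otherwise, $\rho\ge\rho_0$. Inside the cone,
\begin{equation}\label{eq:support}
|x|\le\rho,\qquad |\chi|\le s,\qquad \rho\le t\le\rho^2 .
\end{equation}
We set $G_\pm=\del_\rho\pm\rho^{-1}\del_\chi$ and
\begin{align*}
\Box_0&=-\del_t^2+\del_y^2=-\del_\rho^2-\rho^{-1}\del_\rho+\rho^{-2}\del_\chi^2=\rho^{-2}(-\del_s^2+\del_\chi^2),\\
Q(u,u')&=-\del_tu\,\del_tu'+\del_yu\,\del_yu'=-\tfrac12\big(G_+u\,G_-u'+G_-u\,G_+u'\big).
\end{align*}
The fields $\del_\chi$ and $\del_x$ commute with $G_\pm$ and with $\Box_0$. For $\del^\alpha=\del_\chi^i\del_x^j$ we write
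\[
|u|_k=\sum_{|\alpha|\le k}|\del^\alpha u|,\qquad \|u\|_{k,Z}=\big\||u|_k\big\|_{Z}.
\]
Here the norm is taken in $x$ only, at fixed $(\rho,\chi)$, and $Z$ is one of $L^2$, $L^\infty$, $\Scal=L^2+L^\infty$. The first two cases are abbreviated $\|u\|_{k,2}$ and $\|u\|_{k,\infty}$. We use the same notation when $x$ is replaced by the comoving variable $z=x-\sigma$. The pairing $\la\cdot,\cdot\ra$ is that of $L^2(\RR_z)$. Note that
\begin{equation}\label{eq:sum}
\|uu'\|_{L^2}\lesssim\|u\|_{L^2\cap L^\infty}\|u'\|_{\Scal}.
\end{equation}

The background enters through $\lambda_\pm=\rho G_\pm\sigma_*$, that is,
\[
\lambda_+=2(t+y)g'(t+y),\qquad \lambda_-=2(t-y)f'(t-y).
\]
Since $t\pm y=e^{s\pm\chi}$, the function $\lambda_\pm$ depends only on $s\pm\chi$, and
\begin{equation}\label{eq:lambda}
|\lambda_\pm|_{N+1}\lesssim e^{-|s\pm\chi|},\qquad \lambda_+\lambda_-=0 .
\end{equation}
The weights $w_\pm=\rho^{-1}\min(1,e^{\mp\chi})$ satisfy
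\begin{equation}\label{eq:weights}
t^{-1}\lesssim w_\pm\le\rho^{-1},\qquad w_+w_-\le(\rho t)^{-1},\qquad \rho^{-1}|\lambda_\pm|_{N+1}\lesssim w_\pm .
\end{equation}
Implicit constants may depend on $f,g,R$. They do not depend on $\eps$, or on the parameters $\eps_1,\rho_1$ of Section \ref{sec:stability}.

\subsection{Energy estimates}

For $M>0$ define the bounded ghost weight
\[
q=M\sum_\pm\int_{s\mp\chi}^\infty e^{-2|r|}\,dr .
\]

\begin{proposition}\label{prop:ghost}
Let $m\in\{0,1\}$, and let $u$ solve $\Box_0u+m(u_{xx}-u)=F$. Assume that $u$ has compact support for $\rho$ in bounded intervals. Put $e[u]=u_\rho^2+\rho^{-2}u_\chi^2+m(u_x^2+u^2)$. Then
\[
\frac{d}{d\rho}\int e^qe[u]+\frac M\rho\sum_\pm\int e^qe^{-2|s\mp\chi|}|G_\pm u|^2\le2\int e^q|u_\rho F| .
\]
For $m=1$ the measure is $d\chi\,dx$. For $m=0$ the function $u$ depends only on $(\rho,\chi)$, and the measure is $d\chi$.
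\end{proposition}

\begin{proof}
Multiplication by $-2u_\rho$ gives
\[
\del_\rho e[u]-2\rho^{-2}\del_\chi(u_\rho u_\chi)-2m\,\del_x(u_\rho u_x)+2\rho^{-1}(u_\rho^2+\rho^{-2}u_\chi^2)=-2u_\rho F .
\]
Multiply by $e^q$ and integrate. The derivatives of the weight contribute the integral of $e^q$ times
\[
q_\rho e[u]-2\rho^{-2}q_\chi u_\rho u_\chi=-\frac M\rho\sum_\pm e^{-2|s\mp\chi|}\big(|G_\pm u|^2+m(u_x^2+u^2)\big).
\]
The inequality follows.
\end{proof}

\subsection{Estimates on products and shifts}

Put $n=N/2=125$. When at most $N$ derivatives fall on a product, at most one factor receives more than $n$ of them. We call this the \emph{product rule} and use it throughout. For $\sigma=\sigma_*+\eta$ we write $\widetilde u(\rho,\chi,z)=u(\rho,\chi,z+\sigma)$.

\begin{lemma}\label{lem:shift}
Assume $|\eta_\chi|_n\lesssim1$, and let $n\le k\le N$. At corresponding points $x=z+\sigma$,
\[
|\widetilde u|_k\lesssim|u|_k+|\eta_\chi|_k|u|_n,\qquad |u|_k\lesssim|\widetilde u|_k+|\eta_\chi|_k|\widetilde u|_n .
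\]
\end{lemma}

\begin{proof}
A derivative of $\widetilde u$ of order at most $k$ is a sum of terms $\del^\beta u\prod_i\del_\chi^{j_i}\sigma$, with $j_i\ge1$ and $|\beta|+\sum_i(j_i-1)\le k$. The factors with $j_i\le n+1$ are bounded, and so are the derivatives of $\sigma_*$ that occur. At most one $j_i$ exceeds $n+1$, and in that case $|\beta|\le n$. The second inequality is proved in the same way.
\end{proof}

\subsection{Sobolev and interpolation inequalities}

Let $I$ be an interval of length one. On $I\times\RR$, and also on $I$, we have the standard inequalities
\begin{equation}\label{eq:interp}
\|u\|_{W^{N-2,\infty}}\lesssim\|u\|_{H^N},\qquad
\|u\|_{W^{n+6,\infty}}\lesssim\|u\|_{W^{n,\infty}}^{1-\theta}\|u\|_{W^{N-2,\infty}}^{\theta},\qquad \theta=\frac{6}{123}.
\end{equation}
The value of $N$ was chosen so that $\frac52\theta<\frac18$.

\subsection{Pointwise decay for Klein-Gordon components}

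We shall apply the following one-dimensional estimate for each fixed $\chi$. Its proof is in Appendix \ref{sec:app}. Write $\|u\|_*=\sum_{j\le4}\int\la x\ra^{1/4}|\del_x^ju|\,dx$.

\begin{proposition}\label{prop:disp}
Let $\psi$ be a smooth solution of $\psi_{\rho\rho}-\psi_{xx}+\psi=h$ on $[\rho_0,\rho_1]\times\RR$, compactly supported in $x$. If
\[
\|\psi(\rho_0)\|_*+\|\psi_\rho(\rho_0)\|_*+\sup_\rho\rho^{9/8}\|h(\rho)\|_*\le D,
\]
then
\[
|\psi|+|\psi_\rho|+|\psi_x|\lesssim D\rho^{-1/2},\qquad |\psi_x|\lesssim D\la x\ra^{1/4}\rho^{-3/4}.
\]
\end{proposition}

\section{Hidden structure of the wave and Klein-Gordon components}\label{sec:structure}

\subsection{A flat equation for the Klein-Gordon component}

\begin{proposition}\label{prop:flat}
If $\phi$ solves \eqref{eq:SG}, then $\zeta$ solves
\begin{equation}\label{eq:KG}
\Box\zeta-\zeta=\Ncal:=\tfrac12\sin(\phi/2)\big(\zeta^2+Q(\phi,\phi)\big).
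\end{equation}
\end{proposition}

\begin{proof}
Write $S=\sin(\phi/2)$ and $C=\cos(\phi/2)$. From $\phi_x=\zeta+2S$ we get $\phi_{xx}=\zeta_x+C\zeta+\sin\phi$. Hence $\Box_0\phi=-(\del_x+C)\zeta$. It follows that
\[
\Box_0\zeta=(\del_x-C)\Box_0\phi+\tfrac12SQ(\phi,\phi)=-\zeta_{xx}+(C^2-C_x)\zeta+\tfrac12SQ(\phi,\phi).
\]
Finally, $C_x=-\frac12S\zeta-S^2$, so $C^2-C_x=1+\frac12S\zeta$.
\end{proof}

Both $\zeta$ and $\Ncal$ are supported in the cone, where \eqref{eq:support} holds.

\subsection{Recovering the perturbation}

We shall choose $\sigma=\sigma_*+\eta$ so that
\begin{equation}\label{eq:orth}
v:=\widetilde\phi-K(z)\qquad\text{satisfies}\qquad \la v,K'\ra=0\quad\text{for each }(t,y).
\end{equation}
In terms of $v$, the definition \eqref{eq:zeta} reads
\begin{equation}\label{eq:v-ODE}
(\del_z+\tanh z)v=\tz+B(z,v),\qquad B=2\sin\tfrac{K+v}2-2\sin\tfrac K2-v\cos\tfrac K2 .
\end{equation}
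The function $B$ vanishes to second order at $v=0$. It has bounded derivatives of all orders for $|v|\le1$.

\begin{lemma}\label{lem:T}
For $u$ of at most polynomial growth, set
\[
Ju(z)=\sech z\int_0^z\cosh(z')u(z')\,dz',\qquad \Tcal u=Ju-\tfrac12\la Ju,\sech\ra\sech z .
\]
Then $\Tcal u$ is the unique solution of $(\del_z+\tanh z)\Tcal u=u$ that is orthogonal to $K'$. The kernel of $\Tcal$ is $O(e^{-|z-z'|})$, and $\Tcal1=\tanh z$. For $k\le N$ and $Z\in\{L^2,L^\infty,\Scal\}$,
\[
\|\Tcal u\|_{k,Z}+\|\del_z\Tcal u\|_{k,Z}\lesssim\|u\|_{k,Z}.
\]
\end{lemma}

\begin{proof}
The kernel of $\del_z+\tanh z$ is spanned by $\sech z$, and $\int\sech^2=2$. This gives the first claim. The function $\tanh z$ solves the equation with $u=1$ and is odd, so $\Tcal1=\tanh z$.

For $z'$ between $0$ and $z$ we have $\sech z\cosh z'\le2e^{-|z-z'|}$. The rank-one part of $\Tcal$ has a kernel bounded by
\[
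\tfrac12\sech z\cosh z'\int_{|z'|}^\infty\sech^2r\,dr\lesssim e^{-|z|-|z'|}.
\]
Young's inequality gives the case $k=0$. For higher derivatives, use $[\del_\chi,\Tcal]=0$ and $\del_z\Tcal u=u-\tanh z\,\Tcal u$.
\end{proof}

The operator $\Tcal_a$ in Theorem \ref{thm:scatter} is $\Tcal$ conjugated by the translation $z=x-a$. By \eqref{eq:orth} and \eqref{eq:v-ODE},
\begin{equation}\label{eq:v-T}
v=\Tcal(\tz+B),\qquad G_\pm v=\Tcal\big(G_\pm\tz+\del_vB\,G_\pm v\big),\qquad G_\pm\tz=\big(G_\pm\zeta+\zeta_xG_\pm\sigma\big)^{\sim}.
\end{equation}

We also need $\Ncal$ in the comoving variable. Put
\[
\gamma_\pm=G_\pm v-K'G_\pm\eta-v_zG_\pm\sigma,\qquad S_1=\sin\tfrac{K+v}2-\sech z .
\]
Then $(G_\pm\phi)^\sim=\gamma_\pm-\rho^{-1}\lambda_\pm K'$. Since $\lambda_+\lambda_-=0$,
\begin{equation}\label{eq:N}
\widetilde\Ncal=\tfrac12(\sech z+S_1)\Big(\tz^2-\gamma_+\gamma_-+\rho^{-1}K'(\lambda_-\gamma_++\lambda_+\gamma_-)\Big).
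\end{equation}

\subsection{Divergence form for the wave component}

Define
\[
b=\la v_z,K'\ra=-\la v,K''\ra,\qquad \mu=(1+b/8)^2,\qquad W=\sin(K+v)-\sin K-v\cos K .
\]

\begin{proposition}\label{prop:wave}
If \eqref{eq:orth} holds, then
\begin{equation}\label{eq:wave}
(8+b)\Box_0\eta+2Q(\sigma,b)=-F,\qquad F:=\la W,K'\ra-Q(\sigma,\sigma)\la v,K'''\ra .
\end{equation}
Consequently, the functions $P_\pm=\rho G_\pm\eta+(\mu-1)\sigma_s$ satisfy
\begin{equation}\label{eq:transport}
(\del_s\mp\del_\chi)P_\pm=R_\pm:=\tfrac18\rho^2(1+b/8)F+\del_\chi\big((\mu-1)(\sigma_\chi\mp\sigma_s)\big).
\end{equation}
\end{proposition}

\begin{proof}
In the variables $(t,y,z)$, equation \eqref{eq:SG} becomes
\[
\Box_0v-2Q(\sigma,v_z)-(K'+v_z)\Box_0\sigma+Q(\sigma,\sigma)(K''+v_{zz})+v_{zz}-v\cos K=W .
\]
Pair this with $K'$, and use \eqref{eq:orth}, $\la K'',K'\ra=0$, $K'''=K'\cos K$ and $\Box_0\sigma_*=0$. The result is \eqref{eq:wave}.

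Multiplying \eqref{eq:wave} by $-\frac18\rho^2(1+b/8)$ gives the divergence form
\[
\del_s(\mu\sigma_s)-\del_\chi(\mu\sigma_\chi)=\tfrac18\rho^2(1+b/8)F .
\]
Now $P_\pm=\mu\sigma_s\pm\sigma_\chi-\lambda_\pm$ and $(\del_s\mp\del_\chi)\lambda_\pm=0$. This yields \eqref{eq:transport}.
\end{proof}

The point of \eqref{eq:transport} is that $b$ is no longer differentiated in $s$ on the right-hand side. A derivative in $s$ costs a factor $\rho$, whereas a derivative in $\chi$ does not.

\section{Asymptotic stability}\label{sec:stability}

\subsection{Norms and bootstrap assumptions}

The part of the cone with $t\geq t_0$ and $\rho\le\rho_0+1$ is bounded. On bounded time intervals, the usual energy estimates for $\phi-\phi_*$ and the Sobolev inequality show that its spacetime derivatives of order at most $N+2$ are $O(\eps)$.

The derivative of $\la\phi(t,\cdot+\sigma,y)-K,K'\ra$ with respect to $\sigma$ is $8+b$. So the implicit function theorem gives a smooth $\sigma$ satisfying \eqref{eq:orth} in this initial region. There, the derivatives of $\eta$ and $\zeta$ of order at most $N+1$ are $O(\eps)$. The same theorem continues $\sigma$ uniquely as long as $\|v\|_{L^\infty}$ stays small. Where $t-|y|\le1$ we have $\eta=0$ and $v=0$. For each $(t,y)$, the function $v$ and its derivatives decay exponentially in $z$. Hence all norms below are finite.

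Define the following functions of $(\rho,\chi)$:
\begin{align*}
a_k&=t\Big(\|\zeta\|_{k,\infty}+\|\zeta_x\|_{k,\infty}+\sum_\pm\|G_\pm\zeta\|_{k,\infty}\Big)+\sum_\pm w_\pm^{-1}|G_\pm\eta|_k,\\
A_\pm&=\|G_\pm\zeta\|_{N,2}+|G_\pm\eta|_N,\qquad A=A_++A_-+\|\zeta\|_{N,2}+\|\zeta_x\|_{N,2}.
\end{align*}
Assume that $\sigma$ is defined for $\rho_0\le\rho\le\rho_1$, and that in this region
\begin{equation}\label{eq:boot}
\sup|v|\le\eps_1,\qquad X:=\sup a_n\le\eps_1 .
\end{equation}

\begin{proposition}\label{prop:boot}
There is $\eps_1>0$ such that, for small $\eps$, the assumption \eqref{eq:boot} implies
\[
X+\sup\,t|v|\lesssim\eps .
\]
\end{proposition}

\subsection{Improved estimates and proof of decay}

We assume \eqref{eq:boot} throughout this subsection. Since $\eta_\chi=\frac\rho2(G_+-G_-)\eta$, and $\eta=0$ for $|\chi|\ge s$, we have
\begin{equation}\label{eq:eta}
|\eta_\chi|_k\lesssim a_k,\qquad |\eta_\chi|_N\lesssim\rho A,\qquad |G_\pm\sigma|_k\lesssim w_\pm(1+a_k),\qquad |\sigma|\lesssim s .
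\end{equation}
In particular, Lemma \ref{lem:shift} applies.

\begin{lemma}\label{lem:transfer}
For $n\le k\le N$ and $Z\in\{L^2,L^\infty,\Scal\}$,
\begin{align}
\|v\|_{k,Z}+\|v_z\|_{k,Z}+\|S_1\|_{k,Z}&\lesssim\|\tz\|_{k,Z},\label{eq:tr1}\\
\|G_\pm v\|_{k,Z}&\lesssim\|G_\pm\tz\|_{k,Z}+\|v\|_{k,Z}\|G_\pm v\|_{n,\infty}.\label{eq:tr2}
\end{align}
When $k=n$, the last term can be omitted.
\end{lemma}

\begin{proof}
We prove the bound for $v$ and $v_z$ by induction on $k\ge0$, starting with $Z=L^\infty$. We have $|B|\lesssim\eps_1|v|$. If $|v|_{\min(k-1,n)}\lesssim1$, the chain rule and the product rule give
\[
|B|_k\lesssim\eps_1|v|_k+|v|_{k-1}.
\]
Apply Lemma \ref{lem:T} to the first identity in \eqref{eq:v-T}, and absorb the term containing $\eps_1$. This proves the step. Since $\|\tz\|_{n,\infty}\lesssim\eps_1$, it also supplies the pointwise bound needed for the next step. The same induction now works for the other two spaces.

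We have shown in particular that $|v|_n\lesssim\eps_1$. Hence $|S_1|_k\lesssim|v|_k$, and
\[
|\del_vB\,G_\pm v|_k\lesssim\eps_1|G_\pm v|_k+|v|_k|G_\pm v|_n .
\]
The second identity in \eqref{eq:v-T} gives \eqref{eq:tr2}. If $k=n$, both terms on the right of the last display can be absorbed.
\end{proof}

\begin{lemma}\label{lem:point}
For $n\le k\le N$,
\begin{gather}
|\tz|_k+|v|_k+|v_z|_k+|S_1|_k+|G_\pm v|_k\lesssim a_kt^{-1},\qquad |\gamma_\pm|_k\lesssim a_kw_\pm,\label{eq:point1}\\
|\widetilde\Ncal|_k+|\Ncal|_k\lesssim a_k(\rho t)^{-1}\big(e^{-|x-\sigma|}+\rho^{-1}\big).\label{eq:point2}
\end{gather}
Also,
\begin{equation}\label{eq:lowL2}
\|\tz\|_{n,2}+\|v\|_{n,2}+\|S_1\|_{n,2}+\|\gamma_\pm\|_{n,2}\lesssim\eps_1\rho^{-1/2},\qquad \|\widetilde\Ncal\|_{n,2}\lesssim\eps_1\rho^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:shift}, the last identity in \eqref{eq:v-T}, and \eqref{eq:eta} give $|\tz|_k+|G_\pm\tz|_k\lesssim a_k/t$. Lemma \ref{lem:transfer} then gives the first bound in \eqref{eq:point1}. The second follows from the definition of $\gamma_\pm$ and from \eqref{eq:weights}.

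Let $\mathcal B$ be the large bracket in \eqref{eq:N}. Each of its terms contains $\tz$ or $\gamma_\pm$. By \eqref{eq:weights} and the product rule, $|\mathcal B|_k\lesssim a_k(\rho t)^{-1}$. Another use of the product rule gives \eqref{eq:point2} for $\widetilde\Ncal$. Lemma \ref{lem:shift} transfers it to $\Ncal$.

The support of $\tz$ in $z$ has length at most $2\rho$. So $\|\tz\|_{n,2}+\|G_\pm\tz\|_{n,2}\lesssim\eps_1\rho^{1/2}/t$, and Lemma \ref{lem:transfer} gives the first part of \eqref{eq:lowL2}. The second part follows from $\|\sech z+S_1\|_{n,2}\lesssim1$ and $|\mathcal B|_n\lesssim\eps_1\rho^{-2}$.
\end{proof}

The next estimate is pointwise in $(\rho,\chi)$. The terms in it that are neither small nor integrable in $\rho$ are exactly those that the ghost weight controls.

\begin{lemma}\label{lem:top}
We have
\begin{equation}\label{eq:top}
\|\Ncal\|_{N,2}+|\Box_0\eta|_N\lesssim\frac1\rho\sum_\pm e^{-|s\mp\chi|}A_\pm+\Big(\frac{\eps_1}\rho+\frac1{\rho^2}\Big)A .
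\end{equation}
\end{lemma}

\begin{proof}
Write $\widehat A_\pm=A_\pm+(\eps_1+\rho^{-1})A$, and note that $\widehat A_\pm\lesssim A$. Apply Lemma \ref{lem:shift} to $\zeta$ and to $G_\pm\zeta+\zeta_xG_\pm\sigma$. The term containing $|\eta_\chi|_N\lesssim\rho A$ is multiplied by a low-order factor of size $\eps_1/\rho$. So it is $O(\eps_1A)$ in $L^\infty$. Therefore $\|\tz\|_{N,\Scal}\lesssim A$ and $\|G_\pm\tz\|_{N,\Scal}\lesssim\widehat A_\pm$. Lemma \ref{lem:transfer} and the definition of $\gamma_\pm$ now give
\begin{equation}\label{eq:high}
\|v\|_{N,\Scal}+\|v_z\|_{N,\Scal}+\|S_1\|_{N,\Scal}\lesssim A,\qquad \|G_\pm v\|_{N,\Scal}+\|\gamma_\pm\|_{N,\Scal}\lesssim\widehat A_\pm .
\end{equation}

We estimate \eqref{eq:N} using \eqref{eq:sum} and the product rule.

First consider the part containing $\tz^2-\gamma_+\gamma_-$. Suppose that $S_1$ is absent or receives at most $n$ derivatives. We put the first factor in $L^2\cap L^\infty$, where it is $O(1)$. We put the more differentiated of the other two factors in $\Scal$, and the remaining one in $L^\infty$. This gives $\eps_1A/\rho$. If $S_1$ receives more than $n$ derivatives, we put it in $\Scal$. The other two factors are bounded by $\eps_1\rho^{-1/2}$ in $L^2\cap L^\infty$ and by $\eps_1/\rho$ in $L^\infty$. The contribution is again $O(\eps_1A/\rho)$.

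In the part containing $\rho^{-1}K'\lambda_\mp\gamma_\pm$, we put the derivatives of $K'$ in $L^2\cap L^\infty$. By \eqref{eq:lambda} and \eqref{eq:high}, this part contributes at most a constant times $\rho^{-1}e^{-|s\mp\chi|}\widehat A_\pm$.

Thus $\|\widetilde\Ncal\|_{N,2}$ obeys \eqref{eq:top}. Passing from $\widetilde\Ncal$ to $\Ncal$ costs $|\eta_\chi|_N\|\widetilde\Ncal\|_{n,2}\lesssim\eps_1A/\rho$.

For the wave component, \eqref{eq:point1} and \eqref{eq:high} give
\[
|b|_n+|G_\pm b|_n\lesssim\eps_1/\rho,\qquad |b|_N\lesssim A,\qquad |G_\pm b|_N\lesssim\widehat A_\pm .
\]
Since $-2Q(\sigma,b)=\sum_\pm(\rho^{-1}\lambda_\mp+G_\mp\eta)G_\pm b$, the quantity $|Q(\sigma,b)|_N$ obeys \eqref{eq:top}. The function $W$ vanishes to second order at $v=0$, so $|\la W,K'\ra|_N\lesssim\eps_1A/\rho$. Also, $|Q(\sigma,\sigma)\la v,K'''\ra|_N\lesssim A/\rho^2$. At order $n$, all three terms are $O(\eps_1\rho^{-2})$. We can therefore divide \eqref{eq:wave} by $8+b$ and apply the product rule once more.
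\end{proof}

\begin{lemma}\label{lem:energy}
Let $\eps_1$ be small enough, and put $Y=X^{1-\theta}\eps^\theta$. Then
\begin{equation}\label{eq:middle}
\int_\RR A^2\,d\chi\lesssim\eps^2\rho,\qquad a_{n+6}\lesssim Y\rho^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Set
\[
\Ecal=\sum_{|\alpha|\le N}\iint e^qe[\del^\alpha\zeta]\,d\chi\,dx+\sum_{j\le N}\int e^qe[\del_\chi^j\eta]\,d\chi ,
\]
with $m=1$ in the first sum and $m=0$ in the second. This is comparable to $\int e^qA^2d\chi$, with constants independent of $M$. Proposition \ref{prop:ghost} and Lemma \ref{lem:top} give
\[
\Ecal'+\frac{cM}\rho\sum_\pm\int e^qe^{-2|s\mp\chi|}A_\pm^2\,d\chi
\le\frac C\rho\sum_\pm\int e^qe^{-|s\mp\chi|}A_\pm A\,d\chi+C\Big(\frac{\eps_1}\rho+\frac1{\rho^2}\Big)\Ecal .
\]
Here $c,C>0$ are independent of $M$, because \eqref{eq:top} is pointwise in $\chi$. By Young's inequality,
\[
\Ecal'\le C'\Big(\frac{M^{-1}+\eps_1}{\rho}+\frac1{\rho^2}\Big)\Ecal .
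\]
Fix $M$ large and $\eps_1$ small, so that $C'(M^{-1}+\eps_1)\le1$. Since $\Ecal(\rho_0)\lesssim\eps^2$, Gronwall's inequality gives the first bound.

The weights $t$ and $w_\pm^{-1}$ in $a_k$ vary by bounded factors on unit intervals in $\chi$. They are $O(\rho^2)$ for $|\chi|\le s+1$. So the Sobolev inequality in \eqref{eq:interp} gives $a_{N-2}\lesssim\eps\rho^{5/2}$. Apply the interpolation inequality to each of $\zeta$, $\zeta_x$, $G_\pm\zeta$ and $G_\pm\eta$. This gives $a_{n+6}\lesssim X^{1-\theta}(\eps\rho^{5/2})^\theta\le Y\rho^{1/8}$.
\end{proof}

We now recover the sharp low-order bounds, starting with the Klein-Gordon component.

\begin{lemma}\label{lem:KG}
We have
\begin{align}
|\zeta|_n+|\zeta_x|_n+|G_\pm\zeta|_n&\lesssim(\eps+Y)\,t^{-1},\label{eq:KG1}\\
|\zeta_x|_n&\lesssim(\eps+Y)\la x\ra^{1/4}\rho^{-1/4}t^{-1}.\label{eq:KG2}
\end{align}
\end{lemma}

\begin{proof}
Fix $\chi$ and $|\alpha|\le n$, and put $\psi=\rho^{1/2}\del^\alpha\zeta$. By \eqref{eq:KG},
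\[
\psi_{\rho\rho}-\psi_{xx}+\psi=h:=\rho^{-2}\big(\psi_{\chi\chi}-\tfrac14\psi\big)-\rho^{1/2}\del^\alpha\Ncal .
\]
The source is supported in $|x|\le\rho$. By \eqref{eq:point2} and \eqref{eq:middle}, for $j\le4$,
\[
|\del_x^jh|\lesssim Y\rho^{1/8}t^{-1}\big(\rho^{-1/2}e^{-|x-\sigma|}+\rho^{-3/2}\big).
\]
Using $|\sigma|\lesssim s$, we obtain
\[
\|h\|_*\lesssim Y\rho^{1/8}t^{-1}\big(\rho^{-1/2}s^{1/4}+\rho^{-1/4}\big)\lesssim\frac{Y\rho^{-9/8}}{\cosh\chi}.
\]
The data at $\rho_0$ are $O(\eps)$ and vanish for $|\chi|\ge s_0$. So Proposition \ref{prop:disp} applies with $D\lesssim(\eps+Y)/\cosh\chi$.

Since $t=\rho\cosh\chi$, this proves \eqref{eq:KG2}. It also proves \eqref{eq:KG1} with $\del_\rho$ in place of $G_\pm$. The remaining term $\rho^{-1}|\zeta_\chi|_n$ is $O(Y\rho^{-7/8}t^{-1})$ by \eqref{eq:middle}.
\end{proof}

\begin{lemma}\label{lem:force}
The sources in \eqref{eq:transport} satisfy
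\begin{equation}\label{eq:R}
|R_\pm|_n\lesssim\frac{(\eps+Y)\,e^{-s/8}}{\cosh\chi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $c=\tz|_{z=0}$, so that $|c|_n\lesssim t^{-1}$. Since $\Tcal1=\tanh z$,
\[
r:=v-c\tanh z=\Tcal(\tz-c)+\Tcal B .
\]
By \eqref{eq:KG2}, Lemma \ref{lem:shift} and $|\sigma|\lesssim s$, for $j\le n$,
\[
|\del_\chi^j(\tz-c)|\le\Big|\int_0^z\del_\chi^j\del_z\tz\,dz'\Big|\lesssim(\eps+Y)\la z\ra^{5/4}s^{1/4}\rho^{-1/4}t^{-1}.
\]
By \eqref{eq:point1}, \eqref{eq:boot} and \eqref{eq:middle}, we have $|B|_n\lesssim Y\rho^{1/8}t^{-2}$. The kernel bound for $\Tcal$ therefore gives
\[
|\del_\chi^jr|\lesssim(\eps+Y)\la z\ra^{5/4}\rho^{-1/8}t^{-1},\qquad j\le n .
\]

Write $W=-\frac12v^2\sin K+W_3$. The remainder $W_3$ vanishes to third order at $v=0$, so $|W_3|_n\lesssim Y\rho^{1/8}t^{-3}$. The function $\sin K$ is odd, while $K'$ and $\tanh^2z$ are even. Hence the resonant contribution $c^2\la\tanh^2z\,\sin K,K'\ra$ vanishes, and
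\[
\la v^2\sin K,K'\ra=\la(v+c\tanh z)\,r\sin K,K'\ra .
\]
We conclude that
\[
|\la W,K'\ra|_n\lesssim(\eps+Y)\rho^{-1/8}t^{-2}.
\]
This term contributes to $R_\pm$ as claimed.

The other terms are smaller. By \eqref{eq:eta}, \eqref{eq:point1} and \eqref{eq:middle},
\[
\rho^2|Q(\sigma,\sigma)\la v,K'''\ra|_n+\big|(\mu-1)(\sigma_\chi\mp\sigma_s)\big|_{n+1}\lesssim\frac{a_{n+1}}t\lesssim\frac{Y\rho^{-7/8}}{\cosh\chi}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:wave}
We have $|G_\pm\eta|_n\lesssim(\eps+Y)w_\pm$.
\end{lemma}

\begin{proof}
We treat the upper sign; the other is symmetric. For $j\le n$, integration of \eqref{eq:transport} gives
\[
\del_\chi^jP_+(s,\chi)=\del_\chi^jP_+(s_0,\chi+s-s_0)+\int_{s_0}^s\del_\chi^jR_+(s',\chi+s-s')\,ds' .
\]
The first term is $O(\eps)$, and it vanishes if $\chi\ge s_0$. In the integral, $1/\cosh(\chi+s-s')\lesssim\min(1,e^{-\chi})$. By \eqref{eq:R}, it follows that $|P_+|_n\lesssim(\eps+Y)\rho w_+$. Finally, $|(\mu-1)\sigma_s|_n\lesssim Y\rho^{1/8}t^{-1}\lesssim Y\rho w_+$.
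\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
Lemmas \ref{lem:KG} and \ref{lem:wave} give $X\lesssim\eps+X^{1-\theta}\eps^\theta$. By Young's inequality, $X\lesssim\eps$. The bound for $v$ follows from \eqref{eq:point1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:thm-decay}]
For small $\eps$, the assumption \eqref{eq:boot} holds with $\rho_1=\rho_0+1$. Proposition \ref{prop:boot} improves it strictly, with constants independent of $\rho_1$. For bounded $\rho$, the set $|\chi|\le s$ is compact. So $\sigma$ can be continued, and the quantities in \eqref{eq:boot} depend continuously on $\rho_1$. Hence \eqref{eq:boot} holds for every $\rho_1$, and $|v|\lesssim\eps/t$ for $\rho\geq\rho_0$. Elsewhere, either $v=0$, or $t$ is bounded and $v=O(\eps)$.
\end{proof}

\section{Scattering}\label{sec:scatter}

We now know that $X+Y\lesssim\eps$ on the whole region $\rho\ge\rho_0$. We treat the wave component first.

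\begin{proof}[Proof of \eqref{eq:thm-wave}]
By \eqref{eq:transport} and \eqref{eq:R}, the functions $P_\pm$ converge along characteristics. Thus there are continuous functions $p_\pm$ with
\[
|P_\pm(s,\chi)-p_\pm(s\pm\chi)|\lesssim\eps e^{-s/8}.
\]
Recall that $P_\pm=0$ for $|\chi|\ge s$. If $r\le0$, the line $s\pm\chi=r$ lies in that set, so $p_\pm(r)=0$. If $r\ge2s_0$, the line meets that set at $s=r/2$. Therefore $|p_\pm(r)|\lesssim\eps e^{-r/16}$ for all $r\ge0$. Put $J_\pm(r)=\frac12\int_0^rp_\pm$.

We have $\eta_\chi=\frac12(P_+-P_-)$ and $\eta(s,-s)=0$. So, for $|\chi|\le s$,
\[
\eta(s,\chi)=J_+(s+\chi)+J_-(s-\chi)-J_-(2s)+O(\eps se^{-s/8}).
\]
Taking $\chi=s\to\infty$ shows that $J_+$ and $J_-$ have a common limit $c_0=O(\eps)$. Moreover, $|J_\pm(r)-c_0|\lesssim\eps e^{-r/16}$ for $r\geq0$. Define
\[
f^+(u)=f(u)+J_-(\log u),\qquad g^+(u)=g(u)+J_+(\log u)-c_0,
\]
where $J_\pm(\log u)$ is taken to be zero for $u\le1$.

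If $t-|y|\ge1$, then $t\le\rho^2$. The error in \eqref{eq:thm-wave} is then $O(\eps t^{-1/16}\log t)$. If $t-|y|\le1$, then $\eta=0$ and $t+|y|\ge2t-1$. The error is then $|J_\pm(\log(t+|y|))-c_0|\lesssim\eps t^{-1/16}$, where $\pm$ is the sign of $y$. For bounded $t$ the error is $O(\eps)$.

Undoing the translation in time only shifts the arguments of $f^+$ and $g^+$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scatter}]
For $t\geq\rho_0^2$, the support of $\Ncal$ lies in $\{\rho\ge\rho_0\}$. By \eqref{eq:support} and \eqref{eq:point2},
\[
\|\Ncal(t)\|_{L^2(\RR^2)}^2\lesssim\frac{\eps^2}{t^2}\int_{|y|\le t-1}\frac{dy}{t^2-y^2}\lesssim\eps^2t^{-3}\log t .
\]
For smaller $t$ this norm is $O(\eps)$. Let $U(t)$ be the free Klein-Gordon group, which is unitary on $H^1\times L^2$. Define
\[
(\zeta^+,\del_t\zeta^+)(t)=U(t-t_0)(\zeta,\del_t\zeta)(t_0)-\int_{t_0}^\infty U(t-t')\big(0,\Ncal(t')\big)\,dt' .
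\]
Duhamel's formula for \eqref{eq:KG} gives
\[
\|\zeta-\zeta^+\|_{H^1}+\|\del_t(\zeta-\zeta^+)\|_{L^2}\lesssim\int_t^\infty\|\Ncal(t')\|_{L^2}\,dt'\lesssim\eps t^{-1/3}.
\]

By \eqref{eq:v-T}, we have $v-\Tcal\widetilde{\zeta^+}=\Tcal(\zeta-\zeta^+)^\sim+\Tcal B$. The operator $\Tcal$ is bounded on $L^2$, and the shift $x\mapsto z$ preserves area. By Lemma \ref{lem:transfer} and \eqref{eq:support}, $\|v\|_{L^2(\RR^2)}\lesssim\eps$. Hence
\[
\|B\|_{L^2(\RR^2)}\lesssim\|v\|_{L^\infty}\|v\|_{L^2(\RR^2)}\lesssim\eps^2t^{-1}.
\]
This proves the remaining estimate.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:disp}}\label{sec:app}

For a smooth symbol $p$, put
\[
I_p(\tau,x)=\int_\RR e^{ix\xi\pm i\tau\la\xi\ra}p(\xi)\,d\xi,\qquad \tau\ge0 .
\]
Suppose that $p$ has order at most $-2$. On $\la\xi\ra\sim2^j$, the second derivative of the phase has size $\tau2^{-3j}$. By van der Corput's lemma \cite[Chapter VIII]{St}, this piece contributes $O(\tau^{-1/2}2^{-j/2})$. Since $p$ is also integrable,
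\begin{equation}\label{eq:A1}
|I_p(\tau,x)|\lesssim\la\tau\ra^{-1/2}.
\end{equation}

Next let $p$ have order at most $-4$, and let $\tau\ge1$. In $I_{\xi p}$ we use
\[
\xi e^{\pm i\tau\la\xi\ra}=\frac{\la\xi\ra}{\pm i\tau}\,\del_\xi e^{\pm i\tau\la\xi\ra}
\]
and integrate by parts. Then \eqref{eq:A1} gives $|I_{\xi p}|\lesssim\la x\ra\tau^{-3/2}$. Combining this with \eqref{eq:A1} for $\xi p$, we get, for all $\tau\ge0$,
\begin{equation}\label{eq:A2}
|I_{\xi p}(\tau,x)|\lesssim\la\tau\ra^{-1/2}\min\Big(1,\frac{\la x\ra}{\la\tau\ra}\Big)\le\la x\ra^{1/4}\la\tau\ra^{-3/4}.
\end{equation}

With $\Lambda=(1-\del_x^2)^{1/2}$, we have
\[
\psi(\rho)=\cos\big((\rho-\rho_0)\Lambda\big)\psi(\rho_0)+\frac{\sin((\rho-\rho_0)\Lambda)}{\Lambda}\psi_\rho(\rho_0)+\int_{\rho_0}^\rho\frac{\sin((\rho-\rho')\Lambda)}{\Lambda}h(\rho')\,d\rho' .
\]
Write each of $\psi(\rho_0)$, $\psi_\rho(\rho_0)$ and $h$ as $\Lambda^{-4}u$, where $u$ is obtained by applying $(1-\del_x^2)^2$. The $L^1$ norm of $\la x\ra^{1/4}u$ is controlled by $\|\cdot\|_*$.

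The resulting kernels for $\psi$, $\psi_\rho$ and $\psi_x$ obey \eqref{eq:A1}. Those for $\psi_x$ also obey \eqref{eq:A2}. The proposition now follows from $\la x-x'\ra^{1/4}\lesssim\la x\ra^{1/4}\la x'\ra^{1/4}$ and
\[
\int_{\rho_0}^\rho\la\rho-\rho'\ra^{-\nu}(\rho')^{-9/8}\,d\rho'\lesssim\rho^{-\nu},\qquad \nu\in\{\tfrac12,\tfrac34\}.
\]
\qed

\end{document}
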